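\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\db}{\bar\partial}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}
\title{Shapes of convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Thurston showed that convex polyhedra with prescribed curvatures at their vertices form a complex hyperbolic manifold, and he described its metric completion. We remove the hypotheses that the curvatures are finite in number and add up to $4\pi$. The result is a complete metric of curvature at least $-4$ on spaces of arbitrary convex surfaces, which is complex hyperbolic along every stratum. The proof rests on two-sided estimates for Thurston's metric that are uniform in the number of vertices. When no curvature is prescribed, we obtain a proper metric on the space of all convex surfaces. This space is both a Gromov--Hausdorff limit of Thurston's cone-manifolds and the completion of the space of smooth positively curved spheres.
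\end{abstract}

\section*{Introduction}

A cube keeps its curvature at eight points, a tin can keeps it on two circles, and an egg spreads it everywhere. Other convex surfaces have a dense set of cone points. How far apart are two such shapes?

For polyhedra there is a well-known answer. Fix finitely many curvatures $k_1,\dots,k_n\in(0,2\pi)$ with sum $4\pi$. By Thurston's theorem \cite[Theorem 0.2]{T}, the polyhedra of area $1$ with these curvatures form a complex hyperbolic manifold. Its completion is a cone-manifold of finite volume, obtained by letting vertices collide, and an arithmetic condition on the $k_i$ decides when it is a quotient of complex hyperbolic space. In this paper we extend this geometry to all convex surfaces.

Let $k=(k_1,k_2,\dots)$ be a finite, infinite or empty sequence in $(0,2\pi)$ with sum \emph{at most} $4\pi$. Let $\bar C(k)$ be the set of oriented convex surfaces of area $1$ with points $p_i$ such that the curvature measure is at least $\sum k_i\delta_{p_i}$. These are taken up to orientation-preserving isometry and up to permuting points with equal $k_i$.

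It is convenient to label all the curvature. Let $(\Omega,m)$ be the measure space of total mass $2$ that has a point of mass $m_i=k_i/2\pi$ for each $i$, and an interval for the remaining mass. A \emph{labelled convex surface} is one equipped with a measurable map $z$ from $\Omega$ that pushes $2\pi m$ forward to the curvature measure. Let $X(k)$ be the set of their shapes.

A convex surface is conformally the Riemann sphere, and can be recovered from its curvature measure there. So an orientation-preserving diffeomorphism $f$ of the Riemann sphere turns $z$ into a new labelled convex surface $fz=f\circ z$. We call the orbits \emph{strata}. A stratum is \emph{generic} if $z$ is injective. In Thurston's case, the strata are the usual ones.

\begin{theorem}[Shapes of convex surfaces are complex hyperbolic]\label{main}
For every such sequence $k$, there is a complete length metric $d$ on $X(k)$ with the following properties.
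\begin{description}
\item[(i)] For every $z$ there is a complex hyperbolic space $\CH_z$ and a map $\dev\colon\Diff^+(S^2)\to\CH_z$, whose derivative has dense image everywhere, such that for each smooth isotopy $f_t$ the paths $f_tz$ and $\dev(f_t)$ have the same length. The dimension of $\CH_z$ is $n-3$ for a polyhedron with $n$ vertices, and is infinite for every other surface.
\item[(ii)] Each generic stratum is dense, and $d(y,y')$ is the lower limit of the lengths of the isotopy paths in it whose endpoints tend to $y$ and $y'$. In particular, $d$ is Thurston's metric when $\Omega$ is finite.
\item[(iii)] $X(k)$ and its quotient $\bar C(k)$ have curvature at least $-4$ in the sense of Alexandrov.
\item[(iv)] $\bar C(k)$ is a proper geodesic space. Its topology is that of weak convergence of the curvature measure together with convergence of each $p_i$. It is compact if and only if no subset of $\Omega$ has mass $1$.
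\item[(v)] If $\Omega$ is infinite and $z$ is generic, no $1$-Lipschitz map $\CH_z\to\bar C(k)$ takes $\dev(f)$ to the shape of $fz$ for all $f$. Thus development presents $\bar C(k)$ as a quotient of complex hyperbolic space only in the cases covered by Thurston's criterion.
\end{description}
\end{theorem}

To pass to infinitely many vertices one must know that Thurston's metric neither collapses nor blows up as vertices are subdivided. After a M\"obius transformation, $z\colon\Omega\to S^2\subset\R^3$ has mean zero; we then call it \emph{balanced}. Let $\delta$ be the $L^2$ distance between balanced maps, modulo rotations.

\begin{theorem}[Uniform comparison]\label{compare}
Let $0<\alpha<1/2$. Let $\cK$ be a weakly compact set of balanced measures of mass $2$, all of whose atoms have mass less than $1-\alpha$. There is a constant $C$, depending on $\cK$ and $\alpha$ but not on $k$, such that whenever $z_*m\in\cK$,
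\[
\delta(z,z')\le C\,d(z,z'),\qquad\text{and}\qquad
d(z,z')\le C\,\delta(z,z')^{\alpha}\quad\text{if }\delta(z,z')\le 1/C .
\]
\end{theorem}

The threshold $1-\alpha$ cannot be raised: when two vertices of total mass $M$ collide, the distance to the collision is comparable to $\delta^{1-M}$.

For the empty sequence, $\cS=\bar C(\emptyset)$ is the space of all convex surfaces.

\begin{theorem}[Polyhedra and smooth spheres have the same limit]\label{limit}
As $n\to\infty$, the cone-manifolds $\bar C(4\pi/n,\dots,4\pi/n)$ converge to $\cS$ in the pointed Gromov--Hausdorff sense. Moreover, $\cS$ is the metric completion of the space of shapes of smooth positively curved spheres, with the distance given by complex hyperbolic lengths of isotopies.
\end{theorem}

The finite-dimensional theory is due to Deligne and Mostow \cite{DM} and Thurston, and the cone-manifolds were studied further by McMullen \cite{M}. Veech \cite{V} and Ghazouani and Pirio \cite{GP} extended it to positive genus, still with finitely many cone points. The closest earlier work in infinite dimensions is Donaldson's \cite{D}. He used Berndtsson's convexity theorem to put a K\"ahler metric on the space of complex structures of a Fano manifold, by means of an indefinite Hermitian form. For the sphere, his construction is our developing map on the stratum of smooth positively curved surfaces. He does not treat singular surfaces or completions.

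Debin and Fillastre \cite{DF} carried out an analogous program for convex bodies in the plane, extending the real hyperbolic spaces of polygons of Bavard and Ghys. Belegradek \cite{B} studied the topology of the space of convex surfaces. For finite $\Omega$, the metric $\delta$ is essentially that of the polygon spaces of Kapovich and Millson \cite{KM}. The finiteness of volume in Thurston's theorem concerns finite dimensions, and we add nothing to it.

\section{Convex surfaces and measures}

We regard $S^2$ both as the unit sphere in $\R^3$ and as the Riemann sphere. Half the distance in $\R^3$, and the corresponding norm of a tangent vector $v$ at $x$, are
\[
[x,y]=\frac{|x-y|}{\sqrt{(1+|x|^2)(1+|y|^2)}},\qquad |v|_0=\frac{|v|}{1+|x|^2}.
\]
Let $g_0$ be the round metric of area $1$ and $\sigma$ its area measure. Then $\sigma\{x:[x,y]\le r\}=r^2$.

A \emph{measure} will be a positive measure of mass $2$ on $S^2$, and measures carry the weak topology. A measure is \emph{stable} if all its atoms have mass less than $1$. This is an open condition. For stable $\mu$, put
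\[
\varphi(x)=2\int\log[x,y]\,d\mu(y),\quad \rho=e^{-\varphi}\ge1,\quad
Z(\mu)=\int\rho\,d\sigma,\quad g_\mu=\frac{\rho}{Z(\mu)}\,g_0 .
\]
We write $dA$ for the area measure of $g_\mu$, and $g_\mu=\lambda|dx|^2$ in coordinates. Thus $\partial\log\lambda=-\int d\mu(y)/(x-y)$.

We use two classical facts. First, by theorems of Alexandrov, Reshetnyak and Huber (see \cite{Tr}), $\mu\mapsto g_\mu$ is a bijection from M\"obius classes of stable measures to oriented convex surfaces of area $1$, including doubled plane convex sets. The curvature measure of $g_\mu$ is $2\pi\mu$.

Second, every stable measure has a balanced M\"obius image, unique up to rotation \cite{DE,KM}. The derivative of the center of mass under conformal gradient fields is the invertible matrix $\int(I-xx^T)\,d\mu$. So the balancing transformation can locally be chosen continuously in $\mu$, and smoothly along an isotopy. The only balanced measures that are not stable consist of two antipodal unit masses.

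A \emph{configuration} is a measurable map $z\colon\Omega\to S^2$, up to null sets, such that $\mu_z=z_*m$ is stable. Then $X(k)$ is the set of configurations modulo M\"obius transformations. Write $\|z-z'\|^2=\int[z,z']^2\,dm$. For balanced representatives,
\[
\delta(z,z')=\min_{R\in SO(3)}\|z-Rz'\|.
\]
By continuity of balancing, convergence of configurations in $L^2$ implies convergence in $\delta$.

\begin{lemma}[Broken lines]\label{broken}
Let $h\ge0$ be a function on the plane with $\int_{|\tau-\tau_0|<r}h\le c^2r^{2\alpha}$ for $\tau_0\in\{0,1\}$ and $r\le1$. In the metric $h|d\tau|^2$, the length of the broken line through $0$, $\zeta$, $1$, averaged over $|\zeta-\frac12|<\frac12$, is at most $C_\alpha c$.
\end{lemma}

\begin{proof}
In polar coordinates, the average length of $[0,\zeta]$ is at most a constant times $\int_{|\tau|<1}\sqrt h/|\tau|$. By Cauchy--Schwarz on dyadic annuli, this is at most a constant times $\sum_j c\,2^{-j\alpha}$. The other segment is the same.
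\end{proof}

Observe that if $y\mapsto b(\cdot,y)$ is continuous from $S^2$ to a Banach space, then so is $\mu\mapsto\int b(\cdot,y)\,d\mu(y)$. Hence $\varphi$ depends continuously on $\mu$ in every $L^q$ with $q<\infty$, and $\partial\varphi$ does so in $L^{3/2}$. The observation also applies, in every such $L^q$, to any bounded $b$ that is continuous off the diagonal.

\begin{lemma}[Area is H\"older]\label{holder}
Let $0<\alpha<1/2$, and let $\cK$ be a compact set of measures with all atoms less than $1-\alpha$. On $\cK$, the function $\rho$ depends continuously on $\mu$ in $L^1$, the diameter of $g_\mu$ is bounded, and
\[
|Z(\mu_z)-Z(\mu_{z'})|\le C\|z-z'\|^{2\alpha},
\]
with $C$ independent of $\Omega$.
\end{lemma}

\begin{proof}
Let $p=1/(1-\alpha)$ and $q=1/\alpha>2$. By compactness there are $M<1/p$ and $r>0$ such that every $\mu\in\cK$ gives mass at most $M$ to every disk of radius $2r$. On a disk of radius $r$, Jensen's inequality bounds $\rho^p$ by $r^{-4p}$ times an average of the functions $[\cdot,y]^{-2pM}$. So $\rho$ is bounded in $L^p$. Its integral over a disk of radius $s$ is then $O(s^{2\alpha})$, and Lemma \ref{broken} bounds the diameter.

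Since $|\rho-\rho'|\le(\rho+\rho')|\varphi-\varphi'|$, we have $\|\rho-\rho'\|_1\le C\|\varphi-\varphi'\|_q$. This gives continuity. As $q>2$,
\[
\|\log[\cdot,y]-\log[\cdot,y']\|_q\le C[y,y']^{2/q}.
\]
Therefore $\|\varphi-\varphi'\|_q\le C\int[z,z']^{2\alpha}dm\le C'\|z-z'\|^{2\alpha}$.
\end{proof}

\section{Polyhedra with many vertices}

Fix masses $m_1,\dots,m_n\in(0,1)$ with sum $2$. Let $X^\circ$ be the space of $n$ distinct points $z_i$ modulo M\"obius transformations. The multivalued form
\[
\theta_z=\prod_i(x-z_i)^{-m_i}\,dx
\]
is a closed form with coefficients in a flat unitary line bundle, and $|\theta_z|^2$ is a multiple of $g_{\mu_z}$. We recall the following from \cite[\S\S3, 8]{T} and \cite[\S\S2, 3]{DM}.

The Hermitian form $\frac i2\int\eta\wedge\bar\eta'$ on the cohomology of this bundle has signature $(1,n-3)$. The orthogonal complement of $\theta_z$ consists of the conjugates of the forms $q/\theta_z$, where $q$ is a quadratic differential with at most simple poles at the $z_i$. The class of $\theta_z$ gives local biholomorphisms from $X^\circ$ to $\CH^{n-3}$. The induced metric is Thurston's. Its sectional curvatures lie in $[-4,-1]$, and it has the K\"ahler potential
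\begin{equation}\label{potential}
\Phi=-\log\int|\theta_z|^2=-\log Z(\mu_z)+\sum_i m_i\log(1+|z_i|^2)+\text{const}.
\end{equation}
The Hermitian form can be computed from any closed representatives of size $O(|\theta_z|)$, because near $z_i$ these have primitives of size $O(|x-z_i|^{1-m_i})$.

We first rewrite this metric so that it makes sense for every stable $\mu$. For a smooth vector field $w=w(x)\,\partial/\partial x$, the function
\[
b_w(x,y)=\frac{\partial w(x)+\partial w(y)}2-\frac{w(x)-w(y)}{x-y}
\]
is unchanged by M\"obius changes of coordinate. It is bounded, and continuous off the diagonal. Let $a_w=\int b_w(\cdot,y)\,d\mu(y)+c$, with the constant $c$ chosen so that $\int a_w\,dA=0$. Define
\[
N_\mu(w,u)=\int\bigl(\db w\,\overline{\db u}-a_w\bar a_u\bigr)\,dA,\qquad N_\mu(w)=N_\mu(w,w).
\]

\begin{proposition}[Speed of a polyhedron]\label{speed}
Let $\dot z$ be a velocity of the points $z_i$, and $\mu=\mu_z$. The square of its norm in Thurston's metric equals $N_\mu(w)$ for every smooth $w$ with $w(z_i)=\dot z_i$. It also equals the infimum of $\int|\db w|^2dA$ over these $w$.
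\end{proposition}

\begin{proof}
Scale $\theta=\theta_z$ to have area $1$, and let $f_t$ be the flow of $w$. The derivative at $t=0$ of $f_t^*\theta_{f_tz}$ is
\[
\bigl((a_w+c)\,dx+\db w\,d\bar x\bigr)\,\theta/dx
\]
for some constant $c$. Dropping $c$ projects it orthogonally to $\theta$. This proves the first statement, and shows that $\|\db w\|_{L^2(dA)}$ is at least the speed.

The projected class has an antiholomorphic representative $\beta_0\,d\bar x\,\theta/dx$, and the speed is $\|\beta_0\|_{L^2(dA)}$. Pairing with the conjugate of $q/\theta$ gives $\int q\beta_0=\int q\,\db w$ for all $q$. These are finitely many continuous linear conditions, so we can approximate $\beta_0$ in $L^2(dA)$ by a smooth $\beta$ that also satisfies them. Solve $\db u=\beta-\db w$. By Stokes' theorem, $\sum u(z_i)\operatorname{Res}_{z_i}q=0$ for all $q$. Hence $u$ agrees at the $z_i$ with a holomorphic vector field $h$. The field $w+u-h$ has the required values, and $\db(w+u-h)=\beta$.
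\end{proof}

By a partition of unity in $t$, nearly optimal fields can be chosen smoothly along any smooth path in $X^\circ$. For an isotopy $f_t$ with velocity fields $w_t$, put
\[
\ell_\mu(f_t)=\int N_{(f_t)_*\mu}(w_t)^{1/2}\,dt .
\]
By Lemma \ref{holder} and the observation before it,
\begin{equation}\label{cont}
N_\mu(w,u)\text{ and }\ell_\mu(f_t)\text{ are continuous functions of the stable measure }\mu.
\end{equation}
Finitely supported measures are dense. So for every stable $\mu$ we have $N_\mu\ge0$, that is, $\|a_w\|\le\|\db w\|$ in $L^2(dA)$. In particular, holomorphic fields are null for $N_\mu$.

The next estimate prevents collapse. It holds because $\rho$ is large wherever $\mu$ is concentrated.

\begin{proposition}[Moving curvature costs length]\label{trace}
For every smooth $w$ there is a holomorphic field $h$, depending only on $w$, such that for all stable $\mu$,
\[
\int|w-h|_0^2\,d\mu\le44\int|\db w|^2\rho\,d\sigma .
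\]
Moreover, with $h$ ranging over all holomorphic fields,
\begin{equation}\label{lower}
\min_h\int|w-h|_0^2\,d\mu\le44\,Z(\mu)\,N_\mu(w).
\end{equation}
\end{proposition}

\begin{proof}
A right inverse to $\db$ on vector fields is
\[
G\beta(y)=\frac1\pi\int\frac{\beta(x)}{y-x}\Bigl(\frac{1+\bar xy}{1+|x|^2}\Bigr)^3d^2x,
\qquad |G\beta(y)|_0\le\int\frac{|\beta(x)|}{[x,y]}\,d\sigma(x).
\]
Take $h=w-G\db w$. The integral operator on the right, from $L^2(\rho\sigma)$ to $L^2(\mu)$, composed with its adjoint has the kernel
\[
\kappa(y,y')=\int\frac{d\sigma(x)}{\rho(x)\,[x,y]\,[x,y']}.
\]
By Schur's test it suffices to show that $\int\kappa(y,y')\,d\mu(y')\le44$ for each $y$.

Write $r=[x,y]$ and $b=[y,y']$. By the triangle inequality,
\[
\rho(x)^{-1}\le\rho(x)^{-1/2}\le F(r):=\exp\int\log(r+b)\,d\mu(y'),\qquad F(1)\le4 .
\]
Where $[x,y']\ge b/2$ we have $r+b\le5[x,y']$. This region contributes at most
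\[
10\int_0^1F(r)\int\frac{d\mu(y')}{r+b}\,dr=10\int_0^1F'(r)\,dr\le40 .
\]
Where $[x,y']<b/2$ we have $r>b/2$. Since $\rho\ge1$, this region contributes at most $2$ to $\kappa$, and so at most $4$ to its integral.

Inequality \eqref{lower} follows for polyhedra from the second part of Proposition \ref{speed}, and in general by continuity.
\end{proof}

The factor $Z(\mu)$ is large for long thin surfaces. We next show that such surfaces are far away, whatever the number of vertices.

\begin{proposition}[Thin polyhedra are far away]\label{thin}
\textup{(a)} There is an absolute constant $C$ such that $\diam Q\le Ce^{CL}\diam P$ whenever $P$ and $Q$ are joined by a path of length $L$ in $X^\circ$.

\textup{(b)} The balanced measures of all polyhedra of area $1$ and diameter at most $R$ lie in a compact set of stable measures.
\end{proposition}

\begin{proof}
Let $\gamma_{xy}\colon[0,1]\to P$ be a shortest path from $x$ to $y$. For fixed $x$ and $s$, the map $y\mapsto\gamma_{xy}(s)$ is, off a null set, injective and locally a similarity of ratio $s$. It follows that
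\begin{equation}\label{bishop}
\area B(x,r)\ge r^2\area P/(\diam P)^2\qquad(r\le\diam P).
\end{equation}
Using this map for $s\ge1/2$, and exchanging $x$ and $y$ for $s\le1/2$, we also get
\[
\iint\!\int_0^1\psi(\gamma_{xy}(s))\,ds\,dA\,dA\le2\int\psi\,dA\qquad(\psi\ge0).
\]
This is a case of the segment inequality of Cheeger and Colding \cite{CC}.

(a) Let $D$ be the mean distance between two points of $P$. Apply \eqref{bishop} with $r=\frac14\diam P$ at the ends of a diameter. This gives $D\le\diam P\le256D$.

Move the vertices by a field $w$, and pull back the metrics of area $1$ by its flow. By the computation in Proposition \ref{speed}, the logarithmic derivative of the length element is at most $|a_w|+|\db w|$, and that of the area element is at most $2|a_w|$. Using the old shortest paths as competitors, we find that the upper derivative of $D$ is at most
\[
\diam P\int\bigl(2(|a_w|+|\db w|)+4|a_w|\bigr)dA\le2048\,D\,\|\db w\|_{L^2(dA)} .
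\]
By Proposition \ref{speed}, $\log D$ grows by at most $2048L$ along the path.

(b) Otherwise, after a rotation, such measures $\mu_j$ converge to $\delta_0+\delta_\infty$. For the limit measure, $\rho_\infty g_0$ is a flat cylinder of circumference $2\sqrt\pi$. Split $\mu_j$ into a part supported in shrinking caps about the poles and a part of mass $\epsilon_j\to0$. Correspondingly $\rho_j=\rho_j'\rho_j''$. Here $\rho'_j\to\rho_\infty$ locally uniformly on the cylinder. Also $\rho''_j\ge1$, and $\int\rho_j''\,d\sigma\le1/(1-\epsilon_j)$ by Jensen's inequality.

Fix $T>15R^2$. For large $j$, the ball of radius $T$ for $\rho_jg_0$ about a point of the equator lies in the part of the cylinder within $2T$ of the equator. The $\rho_jg_0$-area of this part tends to $8\sqrt\pi\,T<15T$. But by \eqref{bishop} the ball has area at least $T^2/R^2>15T$, a contradiction.
\end{proof}

A smooth path in $X^\circ$ lifts to a path of balanced configurations whose velocity is orthogonal in $L^2(m)$ to the rotation fields. Call such a lift \emph{horizontal}. Since $\int\dot z\,dm=0$, its velocity is also orthogonal to the conformal gradient fields, and so to all holomorphic fields. By \eqref{lower},
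\begin{equation}\label{horizontal}
\|\dot z\|\le\sqrt{44\,Z(\mu_z)}\cdot\text{speed}.
\end{equation}

\begin{proposition}[Comparison for polyhedra]\label{polycompare}
The inequalities of Theorem \ref{compare} hold for the path metric on $X^\circ$, with $C$ independent of $n$ and of the $m_i$.
\end{proposition}

\begin{proof}
By Lemma \ref{holder} and Proposition \ref{thin}, $Z$ is uniformly bounded along horizontal paths of length at most $1$ that start in $\cK$. So \eqref{horizontal} gives the first inequality when $d<1$. When $d\ge1$ it follows from $\delta\le\sqrt2$.

For the second, we pass from H\"older continuity of a K\"ahler potential to a bound on distance, an idea used by Y.~Li \cite{Li}. Rotate $z'$ so that $\|z-z'\|=\delta$. For each $i$, choose a rotated coordinate in which $z_i=-t_i$ and $z_i'=t_i$, with $0\le t_i\le1$. Then $t_i\le[z_i,z_i']$. In that coordinate put $z_i(\tau)=(2\tau-1)t_i$. This is a holomorphic family from $z(0)=z$ to $z(1)=z'$, with
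\[
\|z(\tau)-z(\tau')\|\le2\delta\,|\tau-\tau'|.
\]
If $\delta$ is small in terms of $\cK$, the measures for $|\tau|\le3$ lie in a fixed compact set to which Lemma \ref{holder} applies.

Points collide for only finitely many $\tau$. Elsewhere, by \eqref{potential}, Thurston's metric pulls back to $\Psi_{\tau\bar\tau}|d\tau|^2$, where
\[
\Psi(\tau)=-\log Z(\mu_{z(\tau)})+\sum_im_i\log\bigl(1+|2\tau-1|^2t_i^2\bigr).
\]
(Rotating the coordinates changes $\Phi$ locally by a harmonic function.) As $\Psi$ is continuous, it is subharmonic across the collisions too. By Lemma \ref{holder}, its oscillation on the disk of radius $2r\le2$ about $0$ or $1$ is at most $C(r\delta)^{2\alpha}$. Integration against a cutoff function gives a bound of the same form for $\int\Psi_{\tau\bar\tau}$ over the disk of radius $r$. Lemma \ref{broken} now gives a path of length at most $C\delta^\alpha$ that avoids the collisions.
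\end{proof}

\section{Infinitely many cone points}\label{construction}

Now let $k$ be arbitrary, and write $X=X(k)$. If $\Omega$ has three points, $X$ is a point, so we exclude this case. A \emph{partition} $\cP$ divides $\Omega$ into finitely many pieces, at least four, with masses in $(0,1)$. Let $X_\cP\subset X$ consist of the configurations that are constant on each piece. Those with distinct values form a copy $X^\circ_\cP$ of Thurston's manifold. We call smooth paths in these manifolds \emph{polyhedral paths}.

\begin{proof}[Construction of $d$ and proof of Theorem \ref{compare}]
By Proposition \ref{polycompare}, the path metric of $X_\cP^\circ$ extends continuously to a metric $d_\cP$ on $X_\cP$.

If $\cQ$ refines $\cP$, then $d_\cQ\le d_\cP$ on $X_\cP$. Indeed, write a path in $X_\cP^\circ$ as $f_tz$, and approximate $z$ by $y\in X^\circ_\cQ$. By \eqref{cont}, the path $f_ty$ has nearly the same length and endpoints.

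Let $d$ be the decreasing limit of the $d_\cP$. It is defined on the union of the $X_\cP$, which is $\delta$-dense in $X$. Apply Proposition \ref{polycompare} to a compact neighborhood of $\cK$. Since its constants do not depend on $\cP$, the metric $d$ satisfies both inequalities. It therefore extends continuously to $X$, and the extension satisfies them too.
\end{proof}

By construction,
\begin{equation}\label{liminf}
d(z,z')=\liminf\ \{\text{lengths of polyhedral paths with ends tending to }z,z'\}.
\end{equation}

\begin{proposition}[Completeness]\label{complete}
The balanced measures of the points of any $d$-bounded set lie in a compact set of stable measures. The space $X$ is a complete length space.
\end{proposition}

\begin{proof}
The first statement follows from \eqref{liminf}, the diameter bound in Lemma \ref{holder}, and Proposition \ref{thin}. By Theorem \ref{compare}, a $d$-Cauchy sequence is then $\delta$-Cauchy. After rotations it converges in $L^2$ to a balanced map, whose measure is stable by the first statement. It converges in $d$ by Theorem \ref{compare} again. Finally, \eqref{liminf} provides approximate midpoints, so $X$ is a length space.
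\end{proof}

In particular, $(X_\cP,d_\cP)$ is the completion of $X_\cP^\circ$.

\begin{proposition}[Curvature bound]\label{curv}
The space $X$ has curvature at least $-4$.
\end{proposition}

\begin{proof}
The claim is that for any points $p,x_1,x_2,x_3$, the three comparison angles at $p$, in the plane of curvature $-4$, add up to at most $2\pi$. This is a closed condition on distances, so it is enough to prove it for each $X_\cP$. Petrunin \cite{P} proved that if a geodesic space satisfies the condition locally, then its completion satisfies it globally. So we need only show that a shortest path in $X_\cP$ between points of $X^\circ_\cP$ stays in $X^\circ_\cP$.

By \cite[\S3]{T} (see also \cite{M}), $X_\cP$ is a cone-manifold. Its singular set is the closure of the strata where two points collide, and the cone angles there are $2\pi(1-m_i-m_j)<2\pi$. Suppose the path has a first singular point. The tangent cone $T$ at that point is a Euclidean cone-manifold with cone angles less than $2\pi$, so it has non-negative curvature \cite{BGP}. The path gives a line through the apex of $T$, one half of which consists of regular points. By the splitting theorem \cite[\S10.5]{BBI}, $T$ is a product with this line as a factor. The apex then has a Euclidean neighborhood. This is impossible, since points with cone angle less than $2\pi$ accumulate at it.
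\end{proof}

\section{Strata}

Fix a configuration $z$, and let $\mu=\mu_z$. Consider pairs $(a,\beta)$ of a function and a Beltrami differential in $L^2(dA)$, with the Hermitian form
\[
\langle(a,\beta),(a',\beta')\rangle=\int(a\bar a'-\beta\bar\beta')\,dA .
\]
For a polyhedron, the pair stands for the form $(a\,dx+\beta\,d\bar x)\,\theta_z/dx$. In general, call a bounded pair \emph{closed} if, as distributions,
\begin{equation}\label{closed}
\db a=\partial\beta+\beta\,\partial\log\lambda .
\end{equation}
Differentiating $b_u$ shows that $(a_u,\db u)$ is closed for every smooth field $u$.

Let $W$ be the closed linear span of $(1,0)$ and these pairs. The vector $(1,0)$ is positive. It is orthogonal to all the $(a_u,\db u)$, on which the form is $-N_\mu\le0$. Divide $W$ by its null space and complete it. The positive lines of the result form a complex hyperbolic space, which we call $\CH_z$. For a polyhedron its dimension is $n-3$, by Proposition \ref{speed}. If $\mu$ has infinite support, the dimension is infinite, by \eqref{lower}.

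Let $f\in\Diff^+(S^2)$ and $\beta_f=\db f/\partial f$. The function
\[
\frac{(f(x)-f(y))^2}{(x-y)^2\,\partial f(x)\,\partial f(y)}
\]
is unchanged by M\"obius changes of coordinate in the source and target. It has no zeros on the complement of the diagonal, which is simply connected. Near the diagonal it is uniformly close to $\bigl(1+\beta_f(x)\,\overline{(x-y)}/(x-y)\bigr)^2$, and $|\beta_f|<1$. So it has a bounded continuous logarithm $L_f$ that is the principal branch near the diagonal. Put
\[
e_f=\exp\Bigl(-\frac12\int L_f(\cdot,y)\,d\mu(y)\Bigr),\qquad\Theta(f)=(e_f,\ e_f\beta_f).
\]
This is a positive vector. For a polyhedron, it stands for a constant multiple of $f^*\theta_{fz}$.

\begin{proposition}[The developing map]\label{develop}
The vector $\Theta(f)$ lies in $W$, and so defines a point $\dev(f)\in\CH_z$. The derivative of $\dev$ has dense image everywhere, and the path $\dev(f_t)$ has length $\ell_\mu(f_t)$.
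\end{proposition}

\begin{proof}
For a polyhedron, $\Theta(f)$ satisfies \eqref{closed} away from the vertices, and also across them because it is bounded. By continuity in $\mu$, it is closed in all cases.

Choose smooth fields $u_j$ with $\db u_j\to e_f\beta_f$ boundedly almost everywhere. Since $\|a_u\|\le\|\db u\|$, the functions $a_{u_j}$ converge in $L^2(dA)$ to some $a$. Passing to the limit in \eqref{closed} gives $\db(e_f-a)=0$. So $e_f-a$ is constant, and $\Theta(f)\in W$.

The derivative of $\Theta$ at the identity in the direction $u$ is $(a_u+\text{const},\db u)$. So the derivative of $\dev$ has dense image there, and $W$ is the closed span of the $\Theta(f)$. To change base point, note that $e_h/\partial h$ is a constant multiple of
\[
\exp\Bigl(-\int\log\frac{h(x)-h(y)}{x-y}\,d\mu(y)\Bigr).
\]
Pull back $a\,dx+\beta\,d\bar x$ by $h$ and multiply by $e_h/\partial h$. This operation is bounded and invertible, and it multiplies the Hermitian form by a positive constant. It takes $\Theta(f)$ for $hz$ to a multiple of $\Theta(fh)$ for $z$. So it gives an isometry
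\begin{equation}\label{base}
\CH_{hz}\to\CH_z,\qquad\dev(f)\mapsto\dev(fh),
\end{equation}
and the derivative has dense image at $h$ as well.

The squared speed of $\dev(f_t)$ is
\[
\frac{|\langle\dot\Theta,\Theta\rangle|^2-\langle\dot\Theta,\dot\Theta\rangle\langle\Theta,\Theta\rangle}{\langle\Theta,\Theta\rangle^2}.
\]
For polyhedra it equals $N_{(f_t)_*\mu}(w_t)$, by Proposition \ref{speed}. Both quantities are continuous in $\mu$, so they are always equal.
\end{proof}

It remains to rule out shortcuts that leave the stratum and rearrange curvature on a very small scale. This needs a version of Stokes' theorem. For a vector field $v$, write $\nabla'v=\partial v+v\,\partial\log\lambda$. The covariant derivative of $v$ for $g_\mu$ is the pair $(\nabla'v,\db v)$. For smooth $w$, the definition of $a_w$ gives
\begin{equation}\label{split}
a_w(x)=\nabla'w(x)-\int w(y)\,\partial_y\log[x,y]^2\,d\mu(y)+\text{const}.
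\end{equation}

\begin{lemma}[Exact is orthogonal to closed]\label{stokes}
Let $v$ be a vector field in $W^{1,2}(S^2)$ with $\nabla'v$ and $\db v$ in $L^2(dA)$. Then $\langle(\nabla'v,\db v),(a_u,\db u)\rangle=0$ for every smooth $u$.
\end{lemma}

\begin{proof}
We truncate twice, the first time as in the theory of magnetic Schr\"odinger operators \cite{LS}. The norm $|v|_g=\sqrt\lambda\,|v|$ is absolutely continuous on almost every line, with gradient at most $\sqrt\lambda\,(|\nabla'v|+|\db v|)$. By dominated convergence, the covariant derivative of $\min(1,M/|v|_g)\,v$ tends to that of $v$ in $L^2(dA)$ as $M\to\infty$. So we may assume that $|v|_g$ is bounded.

The Laplacian of $\varphi$ is a finite measure. Testing it against a truncation of $\varphi$ gives $\int_{\varphi>-T}|\nabla\varphi|^2=O(T)$. Let $\chi$ be a smooth function equal to $0$ below $-1$ and to $1$ above $-1/2$. Then $\chi(\varphi/T)$ tends to $1$ almost everywhere, and its Dirichlet integral is $O(1/T)$. Multiplying by it, we may assume that $v=0$ where $\varphi\le-T$. By a partition of unity, we may also assume that $v$ is supported in a coordinate disk.

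Let $\lambda_T$ be $\lambda$ with $\varphi$ replaced by $\max(\varphi,-T)$. Both $v$ and $\lambda_T$ are bounded and in $W^{1,2}$, so we may test the conjugate of \eqref{closed} against $v\lambda_T$. With $\beta=\db u$, this gives
\[
\int\partial(v\lambda_T)\,\bar a_u=-\int v\,\db(\lambda_T\bar\beta)=\int\db v\,\bar\beta\,\lambda_T .
\]
Since $v$ and its gradient vanish almost everywhere on $\{\varphi\le-T\}$, this is the assertion.
\end{proof}

\begin{proposition}[No shortcuts]\label{length}
The path $f_tz$ has $d$-length $\ell_\mu(f_t)$.
\end{proposition}

\begin{proof}
Approximate $z$ by polyhedra. By \eqref{cont} and \eqref{liminf}, the path is Lipschitz and its length is at most $\ell_\mu(f_t)$. The length of a Lipschitz path is the integral of its metric speed. So it suffices to prove the following. If $f_0$ is the identity, $V$ is the initial velocity, and $d(z,f_{t_j}z)<Lt_j$ for a sequence $t_j\downarrow0$, then $N_\mu(V)\le L^2$. Holomorphic fields are null, so we may assume that all the $f_tz$ are balanced.

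By \eqref{liminf} there are horizontal polyhedral paths $y_{j,s}$, $0\le s\le1$, of speed less than $Lt_j$. They start within $t_j^2$ of $z$ in $L^2$, and end within $t_j^2$ of $R_jf_{t_j}z$ for some rotation $R_j$. By \eqref{horizontal}, $\|\partial_sy_{j,s}\|=O(t_j)$. So their measures $\mu_{j,s}$ tend to $\mu$ uniformly in $s$, and $R_j=I+O(t_j)$. After passing to a subsequence and adding a rotation field to $V$,
\[
(y_{j,1}-y_{j,0})/t_j\to V\circ z\quad\text{in }L^2(\Omega;\R^3).
\]
By Proposition \ref{speed}, we can write $\partial_sy_{j,s}=t_j\,w\circ y_{j,s}$, where $w=w_{j,s}$ is smooth and $\|\db w\|\le L$ in $L^2(dA_{j,s})$. Put $u=w-V$. Then $u\circ y_{j,s}$ is bounded in $L^2(\Omega)$, and its integral over $s$ tends to $0$.

We claim that, along a subsequence,
\begin{equation}\label{claim}
\int_0^1N_{\mu_{j,s}}(u,V)\,ds\to0 .
\end{equation}
Given this, \eqref{cont} and Cauchy--Schwarz finish the proof:
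\[
N_\mu(V)=\lim\int_0^1N_{\mu_{j,s}}(w,V)\,ds\le L\,N_\mu(V)^{1/2}.
\]

To prove the claim, write $u=G\db u+h$ with $h$ holomorphic. By Proposition \ref{trace}, $h$ is bounded in $L^2(\mu_{j,s})$. The support of $\mu$ has at least three points, so $h$ is bounded. Since $\rho\ge1$, the function $|\db u|$ is bounded in $L^2(\sigma)$. Hence $u$ is bounded in $W^{1,2}$, and so in $L^3$. We may assume that $\int u\,ds$ converges weakly in $W^{1,2}$ to a field $v$.

Now apply \eqref{split} to $u$ and $\mu_{j,s}$, integrate over $s$, and take limits as distributions. The first term tends to $\nabla'v$, because $\partial\varphi_{j,s}\to\partial\varphi$ in $L^{3/2}$. The second, paired with a smooth function, has the form $\iint\xi(u\circ y_{j,s})\,dm\,ds$ for a smooth $1$-form $\xi$. This tends to $0$, because $y_{j,s}\to z$ in $L^2$ and $\int u\circ y_{j,s}\,ds\to0$. The constants are bounded, because all the other terms are bounded in $L^1$. So along a subsequence,
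\[
\int_0^1(a_u,\db u)\,ds\to(\nabla'v+c,\ \db v)\quad\text{as distributions}.
\]

Let $r=\sqrt{\rho/Z}$. Both $r_{j,s}\to r$ and $1/r_{j,s}\to1/r$ in $L^2(\sigma)$, uniformly in $s$. The pairs $r_{j,s}(a_u,\db u)$ are bounded in $L^2(\sigma)$. It follows that their integrals over $s$ converge weakly in $L^2(\sigma)$ to $r(\nabla'v+c,\db v)$. In particular, Lemma \ref{stokes} applies to $v$.

On the other hand, the pairs $r_{j,s}(a_V,\db V)$, formed with $\mu_{j,s}$, converge strongly in $L^2(\sigma)$, uniformly in $s$. So the integral in \eqref{claim} tends to
\[
-\langle(\nabla'v+c,\db v),(a_V,\db V)\rangle .
\]
This is $0$, by Lemma \ref{stokes} and because $a_V$ has mean zero.
\end{proof}

\section{Proof of main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The metric was constructed in Section \ref{construction}, and it is a complete length metric by Proposition \ref{complete}. Part (i) follows from Propositions \ref{develop} and \ref{length}.

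(ii) Let $z$ be injective, and let $y$ be constant on the pieces $\Omega_i$ of a partition. Choose disjoint compact subsets of the sets $z(\Omega_i)$ with nearly full $\mu_z$-measure. By the Besicovitch covering theorem, nearly all of this measure is covered by finitely many disjoint closed disks, each meeting only one of the compact sets. Some diffeomorphism $h$ shrinks each disk into a small neighborhood of the corresponding value of $y$. Then $hz$ is close to $y$ in $L^2$. So the stratum is dense.

By \eqref{cont}, a polyhedral path $f_ty$ is approximated, in length and endpoints, by the path $f_thz$. Together with \eqref{liminf} and (i), this proves (ii).

(iv) The measure-preserving automorphisms $\pi$ of $\Omega$ preserve $d$ and $\delta$. Put
\[
\bar d(z,z')=\inf_\pi d(z,z'\circ\pi),
\]
and define $\bar\delta$ in the same way. On the interval in $\Omega$, the infimum of the $L^2$ distance over rearrangements is the Wasserstein distance between the image measures, as one sees from step functions. So $\bar\delta$ is a metric on $\bar C(k)$ with the stated topology. It extends to the compact space of all balanced data, stable or not.

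The inequalities of Theorem \ref{compare} pass to $\bar d$ and $\bar\delta$, so $\bar d$ is a metric with the same topology. Closed balls are compact, by Proposition \ref{complete}. A quotient of a length space is a length space, so $\bar C(k)$ is geodesic.

If no subset of $\Omega$ has mass $1$, all balanced maps are stable, and $\bar C(k)$ is compact. Otherwise, split such a subset into parts of positive mass $a,b$, and its complement into parts of positive mass $a',b'$. Glue triangles with sides $a,b$ and $a',b'$ along a common base of length slightly less than $1$. The directions of the sides of the resulting quadrilateral form a balanced stable configuration. As the base tends to length $1$, its measure tends to an unstable one. So $\bar C(k)$ is not compact.

(iii) For $X(k)$ this is Proposition \ref{curv}. Given $p,x_1,x_2,x_3$ in $\bar C(k)$, lift them so that the three distances from $p$ are nearly preserved. The other three distances can only increase, and comparison angles increase with the opposite side. So the inequality descends.

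(v) Suppose that $\bar d(fz,f'z)$ is at most the distance from $\dev(f)$ to $\dev(f')$, for all $f$ and $f'$. By \eqref{base}, the same holds at every point of the stratum of $z$. Both sides are continuous in the configuration. By (ii), the inequality therefore holds for all configurations. In particular, a polyhedral path whose development is closed must have isometric ends.

As $\Omega$ is infinite, it has a partition with at least five pieces, two of which have total mass $M<1/3$. By \cite[\S3]{T}, a polyhedron in which these two vertices are close is described by the polyhedron $P$ in which they have merged, together with a short vector $\zeta$ from the merged vertex to one of them. The other lies in the opposite direction. The coordinates of $P$, together with $\zeta$, are linear coordinates for the development. Choose $P$ with no nontrivial orientation-preserving symmetry fixing the merged vertex.

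Turn $\zeta$ through an angle of $2\pi$. The development closes up. But the cone angle at the vertex is $2\pi(1-M)$, so the pair ends up turned by $2\pi M$, which is positive and less than half the cone angle. An orientation-preserving isometry between the two ends would preserve the closest pair of vertices, and so would induce a symmetry of $P$ realizing this turn. There is none, and we have a contradiction.
\end{proof}

\section{The space of all convex surfaces}

\begin{proof}[Proof of Theorem \ref{limit}]
Let $C_n=\bar C(4\pi/n,\dots,4\pi/n)$, with its metric $d_n$. We regard it as a subset of $\cS$, and take any convergent sequence of base points. Dividing the interval $\Omega$ into $n$ equal parts shows that $\bar d\le d_n$. Every point of $\cS$ is a limit of points $P_n\in C_n$. Since $\cS$ is proper, it suffices to show that
\[
\limsup d_n(P_n,Q_n)\le\bar d(P,Q)\qquad\text{when }P_n\to P,\ Q_n\to Q .
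\]

By \eqref{liminf}, there is a polyhedral path $f_ty$ of length less than $\bar d(P,Q)+\epsilon$ whose ends are within $\epsilon$ of $P$ and $Q$ in $\bar\delta$. Round its masses to multiples of $2/n$, keeping their sum. By \eqref{cont} and Proposition \ref{length}, for large $n$ the same isotopy gives a path in $C_n$ of length less than $\bar d(P,Q)+\epsilon$. By Birkhoff's theorem, the Wasserstein distance between two systems of $n$ equal masses is realized by a permutation. So Theorem \ref{compare} joins the ends of this path to $P_n$ and $Q_n$ at a cost $O(\epsilon^\alpha)$, uniformly in $n$. This proves the first statement.

Call a measure \emph{smooth} if it has a smooth positive density. By Moser's theorem, any two smooth measures are related by an isotopy. Let $d_\infty$ be the distance between smooth shapes given by the infimum of $\ell_\mu(f_t)$. Smooth shapes are dense in $\cS$, and $\bar d\le d_\infty$ by Proposition \ref{length}. We must prove the reverse inequality.

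For smooth $\mu$, integration by parts gives Bochner's identity
\[
\int\bigl(|\nabla'w|^2-|\db w|^2\bigr)dA=\pi\int|w|_g^2\,d\mu .
\]
The pairs $(\nabla'w,\db w)$ and $(a_w,\db w)$ are orthogonal by Lemma \ref{stokes}, and their difference has non-negative square. Hence
\begin{equation}\label{transport}
N_\mu(w)\le\pi\int|w|_g^2\,d\mu .
\end{equation}

Let $\mu$ be a smooth measure in a set $\cK$ as in Lemma \ref{holder}, and let $\mu_s=u_s\sigma$ be its evolution under the heat equation of $g_0$. This evolution is produced by the isotopy with velocity $-\nabla\log u_s$. The Li--Yau inequality \cite{LY} says that $|\nabla u|^2/u-\partial_su\le u/s$. So $\int|\nabla\log u_s|^2\,d\mu_s\le2/s$.

The potential $\varphi$ also evolves by the heat equation. By Jensen's inequality, $\rho_s$ is at most the heat evolution of $\rho$. The $L^p$ bound in the proof of Lemma \ref{holder} then gives $\sup\rho_s\le Cs^{-(1-\alpha)}$ for $s\le1$. By \eqref{transport}, the speed at time $s$ is at most $Cs^{-1+\alpha/2}$. Therefore
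\[
d_\infty(\mu,\mu_s)\le Cs^{\alpha/2},\qquad\text{uniformly on }\cK .
\]

Suppose two sequences of smooth measures $\mu^j$ and $\nu^j$ have the same stable limit. For fixed $s$, the measures $\mu_s^j$ and $\nu^j_s$ converge in $C^\infty$ to the same smooth measure. The straight line between them is produced by vector fields that tend to $0$ in $C^1$. Letting $s\to0$, we conclude that $d_\infty(\mu^j,\nu^j)\to0$.

Finally, let $P$ and $Q$ be smooth. Take polyhedral paths whose lengths tend to $\bar d(P,Q)$ and whose ends tend to $P$ and $Q$. In each, replace the initial measure by a very close smooth measure, and keep the isotopy. By \eqref{cont}, the lengths and ends have the same limits as before. By the last paragraph, the ends converge to $P$ and $Q$ in $d_\infty$. So $d_\infty(P,Q)\le\bar d(P,Q)$.
\end{proof}

The arguments above leave two questions open. Can the exponent in Theorem \ref{compare} be taken larger than $1/2$ when all atoms are small? And how singular can a convex surface be, if it lies on a shortest path in $\cS$ between two smooth ones?

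\end{document}
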